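# Channel assignment with a base independent of the weights, and bandwidth in subexponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cygan and Kowalik asked whether channel assignment with weights bounded by a constant $\ell$ can be solved in time $c^n$ with $c$ independent of $\ell$. We show that it can, with $c=2+o(1)$, even when $\ell$ grows moderately with $n$. For all polynomially bounded weights we reduce the running time from $2^{\Theta(n\log\ell)}$ to $2^{O(n(\log \ell)^{1/2+\varepsilon})}$. We also compute the bandwidth of a graph in time $2^{o(n)}$, improving on $O(4.383^n)$. We use the interpolation method that recently refuted the Exponential Time Hypothesis, and prove the form of it that we need.

## 1. Introduction

In *channel assignment* we are given a set $V$ of $n$ vertices, symmetric weights $w(u,v)\in\{0,\dots,\ell\}$ and a span $s$. An assignment $c:V\to[s]$ is *proper* if $|c(u)-c(v)|\ge w(u,v)$ for all $u\ne v$. We also allow each vertex a list of permitted values. Without lists the minimum span is at most $(n-1)\ell+1$, so we assume $s\le n^{O(1)}$.

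The *bandwidth* problem has the opposite constraints. It asks for the least $\beta$ such that some bijection $c:V\to[n]$ has $|c(u)-c(v)|\le\beta$ on every edge of a given graph.

### Previous results

For channel assignment, McDiarmid [14] obtained time $O^*((2\ell+1)^n)$, Král' [13] obtained $O^*((\ell+2)^n)$, and Cygan and Kowalik [6] obtained $O^*((\ell+1)^n)$. Cygan and Kowalik, who take $\ell$ to be a constant, named a base independent of $\ell$ as the central open problem. The best bounds I know of are the following.

- Channel assignment: the better of [6] and the $O^*((2\sqrt{\ell+1})^n)$ bound of Kowalik and Socała [12], or $O^*(n!)$ for large weights.
- The special case of $L(2,1)$-labelling: $O^*(2.6488^n)$ [10].
- The case $\ell=1$, which is the chromatic number: $O^*(2^n)$ [2].
- Bandwidth: $O(4.383^n)$, by Cygan and Pilipczuk [7].

Socała [18] showed that the Exponential Time Hypothesis (ETH) excludes time $2^{o(n\log n)}$ for unrestricted weights.

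In October 2026, ETH was refuted [5, 16]. Subexponential algorithms followed for Hamiltonicity [11] and for Set Cover with small sets [3, 11]. The new SAT algorithms divide the exponent by about $\sqrt{\log n}$. An assignment or a layout can take $\Theta(n\log n)$ bits and be subject to $\Theta(n^2)$ constraints, so applying them directly does not even give $2^{O(n)}$.

### New results

**Theorem 1.** For every fixed $\ell$, the proper assignments can be counted deterministically in time $2^{n+o(n)}$. For all $\ell\le 2^{(\log n)^{1/11}}$, they can be counted by a randomized algorithm in time
$$2^{\,n+O(n(\log\ell+\log\log n)^5/\sqrt{\log n})}=2^{n+o(n)}.$$

This answers the question of [6]. In particular, $L(p,q)$-labelling takes time $2^{n+o(n)}$ for all fixed $p,q$.

**Theorem 2.** Fix $\varepsilon>0$. For $2\le\ell\le n^{O(1)}$, the proper assignments can be counted deterministically in time $2^{O(n(\log\ell)^{1/2+\varepsilon})}$.

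So polynomially bounded weights admit time $2^{o(n\log n)}$. In both theorems, an optimal assignment can be found by shrinking the lists one at a time.

**Theorem 3.** The bandwidth of an $n$-vertex graph can be computed by a randomized algorithm in time $2^{O(n/(\log n)^{1/23})}$.

The randomized algorithms err with probability $2^{-\Omega(n)}$. All the improvements are asymptotic rather than practical.

Two questions remain open. A base below 2 in Theorem 1 would improve the best bound for the chromatic number. A $c^n$ algorithm for unrestricted weights would, by Socała's reduction, solve sparse 3-SAT on $N$ variables in time $2^{O(N/\log N)}$, which is beyond [5, 16].

### Sources of the ideas

Lemma 4 is a version of the rational interpolation method of [16], following the outline in [3, Theorem 2.2]. I claim no novelty for its mechanism. A recursive speed-up also appears in [5]. We use sampling in the style of Clarkson [4], branching in the style of the sparsification lemma [9], Baker's shifting [1], and inclusion–exclusion as in [2, 6]. Lemma 7 is known [8, 15], and Lemma 8 is close to an observation of Postnikov [17]. The main new content is the three decompositions in Sections 4–6, including the sparsification lemma for difference constraints (Lemma 9).

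### Conventions

Logarithms are binary, $\lambda=\log n$, and $n$ is sufficiently large. To *guess* is to try all possibilities.

We use the following standard dynamic program. Scan the values in increasing order, recording for each vertex whether it is unassigned, has a specified one of the last $\ell-1$ values, or has an earlier value. This counts the proper assignments of a set $X$ in time $(2\ell+2)^{|X|}n^{O(1)}$. It accommodates lists and multiplicative weights on vertex–value pairs.

## 2. Compressing a sum of products

A *sum–product* is an expression $Z=\sum_x\prod_f\Phi_f$. Each *factor* $\Phi_f$ is a function of a set of Boolean variables, its *scope*, and every variable lies in some scope. Values lie in a ring $\mathcal A=\mathbb Q[z_1,\dots,z_h]/(z_1^{e_1},\dots,z_h^{e_h})$.

Some variables may be declared *outer*. They are not summed over, so $Z$ is a function of them. The other variables are *inner*. The *size* of $Z$ is the sum of the scope sizes, and its *width* is the largest scope size.

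An *incidence* is a pair $e=(f,x)$ with $x$ an inner variable in the scope of $f$. Give each incidence its own indeterminate $y_e$. For fixed outer values, write each factor as a multilinear polynomial in its own indeterminates. The *degree* of $Z$ is the largest total degree of the product of these polynomials, over all outer values. It is at most the size, and can be much smaller because $\mathcal A$ has nilpotents.

In our applications there are $n^{O(1)}$ factors, the rings have dimension $2^{\mathrm{polylog}\,n}$, and the rationals have $n^{O(1)}$ bits. We suppress the resulting overheads, which never affect our bounds.

**Lemma 4.** Let $r\ge2$ and $Q\ge1$ be integers, let $0<\tau\le1/2$, and put $\delta=\sqrt{\log(1/\tau)/Q}$. Let $Z$ have size at most $M$ and degree at most $d$. Suppose that its width, and the number of factors containing any one inner variable, are at most $M/r^{4Q}$.

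Then $Z$ is an explicit sum of $2^{O(\tau MQ+r^2\log M)}$ terms $\Lambda(Z')$. Here $Z'$ is a sum–product with the same outer variables, over $\mathcal A$ extended by one truncated indeterminate, and $\Lambda$ is an explicit $\mathcal A$-linear map. Moreover:

1. $Z'$ has $r$ factors and width $O(M/r)$.
2. $Z'$ has $O(r^2+\delta d\log(2+M/(\delta d)))$ inner variables, each in at most two factors. No outer variable is in more factors than before.
3. A factor of $Z'$ can be evaluated with $2^{O(M/r)}$ ring operations and evaluations of factors of $Z$.

*Proof.* **Labels.** Put $D=r^Q$. We give every factor a label $a\in[r]^Q$ and every inner variable a label $b\in[r]^Q$.

Label the factors greedily, so that each label receives total scope size at most $2M/D$. Let $n_{ab}$ be the number of incidences with labels $(a,b)$. If the variables are labelled independently and uniformly, then
$$\mathbb E\,n_{ab}\le 2M/D^2,\qquad \sum_{a,b}\mathrm{Var}(n_{ab})\le\sum_x\deg(x)^2\le M^2/D^4,$$
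where $\deg(x)$ counts the factors containing $x$. The method of conditional expectations therefore finds labels with every $n_{ab}\le3M/D^2$.

Take $\lfloor 3M/D^2\rfloor$ arrays, each indexed by all pairs $(a,b)$. Put every incidence in its own array entry, at the index given by its labels. An assignment to the inner variables turns each array into a vector $u\in\{0,1\}^{D^2}$. An occupied entry holds the value of its variable, and an unoccupied entry holds 0.

**A polynomial family of operators.** Let $\sigma_i$ be the operator on arrays that swaps the coordinates $a_i$ and $b_i$ of the index. These operators are commuting involutions. Write $\sigma_J=\prod_{i\in J}\sigma_i$.

Put $R=\lceil\sqrt{2Q\ln(2/\tau)}\rceil$. Choose a polynomial $p$ of degree at most $R$ with $p(\kappa)=(-1)^\kappa$ for every integer $\kappa$ within $R/2$ of $Q(r-1)/(2r)$. Define
$$G(T)=\sigma_{[Q]}\;p\Big(\sum_{i=1}^Q\Big(1-\frac Ti\Big)\frac{1-\sigma_i}2\Big)=\sum_{J\subseteq[Q]}\gamma_J(T)\,\sigma_J .$$
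Each $\gamma_J$ has degree at most $R$. At $T=j\in[Q]$ the argument of $p$ does not involve $\sigma_j$. Hence
$$\gamma_J(j)=0\quad\text{whenever }j\notin J. \tag{1}$$

The swap on $\mathbb Q^{[r]\times[r]}$ has the orthogonal eigenbasis $e_{gg}$, $e_{gh}\pm e_{hg}$ $(g<h)$. A fraction $(r-1)/(2r)$ of these vectors are antisymmetric. Their $Q$-fold tensor products form an orthogonal basis of the arrays.

On a product with $\kappa$ antisymmetric terms, $G(0)$ has eigenvalue $(-1)^\kappa p(\kappa)$. By Hoeffding's inequality this equals 1 for all but $\tau D^2$ basis vectors. Call the exceptions *bad*. The vector $\mu=u-G(0)u$ is determined by the inner products of $u$ with the bad vectors.

**Interpolation.** For each array put $y(T)=\mu+G(T)u$, and let
$$Z(T)=\sum_x\prod_f\Phi_f(y(T)).$$
Then $Z(0)=Z$ and $\deg Z(T)\le dR$. Put $q=\lfloor dR/Q\rfloor=O(\delta d)$. Since $Q(q+1)>dR$, Hermite interpolation expresses $Z(0)$ as a sum of linear functions of the expansions $Z(j+\eta)\bmod\eta^{q+1}$, for $j\in[Q]$.

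**One expansion.** Fix $j$. The *group* of a factor or variable is the $j$-th coordinate of its label.

On the support of a bad vector, $b_j$ takes at most two values. So its inner product with $u$ is a sum of at most two linear forms. Each form involves the variables of one group and takes integer values in $[-2^Q,2^Q]$. Over all arrays there are at most $6\tau M$ such forms. Split the sum over $x$ according to their values. This gives $2^{O(\tau MQ)}$ cases. In each case every $\mu$ is fixed, and the restriction on $x$ is a separate condition on each group.

Let $E_{gh}$ be the set of incidences whose factor is in group $g$ and whose variable is in group $h$. For $e\in E_{gh}$ write $y_e=y'_e+y''_e$, where
$$y'_e=\mu_e+\sum_{J\ni j}\gamma_J(j+\eta)(\sigma_Ju)_e,\qquad y''_e=\sum_{J\not\ni j}\gamma_J(j+\eta)(\sigma_Ju)_e .$$
Then $y'_e$ depends only on variables of group $g$, and $y''_e$ only on variables of group $h$. By (1), $\eta$ divides $y''_e$.

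Expand the multilinear factors in the $y''_e$. Modulo $\eta^{q+1}$, the current case contributes
$$\sum_{|I|\le q}\ \prod_{g\in[r]}\Psi_g,\qquad 
\Psi_g=\sum_{x_g}\ \prod_{f\text{ in group }g}(\partial_{I_f}\Phi_f)(y')\prod_{h}\ \prod_{e\in I\cap E_{hg}}y''_e .$$
Here $I$ is a set of incidences and $I_f$ is its part at $f$. The sum over $x_g$ runs over the assignments to group $g$ that satisfy that group's condition.

Finally, split according to the $r^2$ numbers $|I\cap E_{gh}|$. Encode each set $I\cap E_{gh}$ by its index among the subsets of $E_{gh}$ of that size, and let invalid indices give value 0. These codes are the new inner variables. They have at most $r^2+\log\binom M{\le q}$ bits in total, and the code for $(g,h)$ is read only by $\Psi_g$ and $\Psi_h$.

The factors of a group have total scope size at most $2M/r$. The variables of a group have at most $3M/r$ incidences. Properties 1–3 follow. ∎

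## 3. Binary constraints

In this section $b$ is an integer with $\frac1{10}\log\lambda\le b\le\lambda^{1/10}$, and $k=2^b$.

**Lemma 5.** Consider a sum–product whose inner variables form $n$ words of $b$ bits, with two kinds of factors:

- $0/1$ *constraints* on pairs of words, with each word in at most $k^3$ constraints;
- further integer-valued factors, which may read outer variables. These have total size $O(nb)$ and width at most $n^{2/3}$, and each bit is in $O(1)$ of them.

A randomized procedure, correct with probability at least $1-2^{-4n}$, writes this sum–product as a sum of $2^{O(n/k)}$ terms $\Lambda(Z')$ with $\Lambda$ linear over $\mathbb Q$. Each $Z'$ has width $O(nb/k)$ and $O(nb^5/\sqrt\lambda)$ inner variables. The occurrence bounds of Lemma 4 hold, and a factor of $Z'$ takes $2^{O(nb/k)}$ operations and evaluations.

The same holds deterministically with $O(nk^3b^3/\sqrt\lambda)$ inner variables.

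*Proof.* Apply Lemma 4 with
$$M=\Theta(nbk^3),\qquad r=k^4,\qquad Q=\lfloor\lambda/(64b)\rfloor,\qquad \tau=k^{-4}\lambda^{-2}.$$
Its hypotheses hold because $r^{4Q}\le n^{1/4}$ and $k=n^{o(1)}$. Also $\delta=\Theta(b/\sqrt\lambda)$. Taking $d=M$ gives the deterministic statement. For the randomized statement, it suffices to reduce the degree to $O(nb^3)$ first.

Give each constraint an independent random *level* in $\{1,\dots,3b+1\}$. Level 1 has probability $k^{-3}$, and level $i\ge2$ has probability $2^{i-2}k^{-3}$. Put $t=10nb$.

The probability that more than $t$ constraints have level 1 is at most $(en/t)^t\le2^{-t}$. Now fix an assignment and a level $i\ge2$. A constraint of level at most $i$ has level exactly $i$ with probability $1/2$. So with probability at most $2^{-t}$, the assignment violates no constraint below level $i$ but more than $t$ at level $i$.

Take a union bound over the levels and the $2^{nb}$ assignments. With probability at least $1-2^{-4n}$, every assignment that violates a constraint violates between 1 and $t$ constraints at some level.

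Work over $\mathbb Q[z_1,\dots,z_{3b+1}]/(z_i^{t+1})$. Replace each constraint of level $i$ by the factor $1-z_i\cdot[\text{violated}]$, and at the end take the sum of all coefficients. An assignment with $v_i$ violations at level $i$ gets the multiplier
$$\prod_i\sum_{a=0}^t(-1)^a\binom{v_i}a .$$
This is 1 if all $v_i=0$, and 0 if some $v_i\in[1,t]$. So the value of the sum is unchanged. The degree is now at most $2bt(3b+1)+O(nb)=O(nb^3)$. ∎

**Corollary 6.** Consider $n$ variables with at most $k$ values each, arbitrary binary constraints, and integer weights of polynomial length on variable–value pairs. The weighted number of solutions can be computed in time $2^{O(nb/k+nb^5/\sqrt\lambda)}$, with error probability at most $2^{-3n}$. It can be computed deterministically in time $2^{O(nb/k+nk^3b^3/\sqrt\lambda)}$.

*Proof.* While some remaining variable–value pair $(v,\alpha)$ conflicts with at least $k^2$ remaining pairs of other variables, branch. Either delete $(v,\alpha)$, or fix $v=\alpha$ and delete the conflicting pairs. This partitions the solutions.

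A path has at most $nk$ branchings, and at most $n/k$ are of the second kind. So there are $2^{O(nb/k)}$ leaves. At a leaf, each variable can conflict with at most $k^3$ others. Apply Lemma 5, with the lists and weights as the further factors, and evaluate each $Z'$ by brute force. ∎

## 4. Proof of Theorem 1

The idea is to cut the range of values into a short part, which may receive many vertices, and long parts that each receive few. Corollary 6 handles the short part, dynamic programming handles the long parts, and one inclusion–exclusion combines them.

Put $r=\lceil\lambda\rceil$ and $b=\lceil\log(2r^2\ell+1)\rceil$.

**Profiles.** Given an assignment $c$, sort the vertices by their *keys* $(c(v),v)$. The *pivots* are the vertices of ranks $\lceil in/r\rceil$, for $i\in[r]$. Let $\rho(\alpha)$ be the distance from the value $\alpha$ to the nearest value of a pivot. Define the disjoint *rings*
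$$B_t=\{\alpha\in[s]: t\ell\le\rho(\alpha)<(t+1)\ell\},\qquad t\in[r].$$
The *profile* of $c$ consists of the keys of the pivots and the numbers $|c^{-1}(B_t)|$. There are $n^{O(r)}$ profiles, and we count the assignments of each profile separately.

Fix a profile. It prescribes the values of the pivots, which we enforce by lists. It also prescribes how many vertices fall in each of $r$ key intervals and each of $r$ rings. Mark these $2r$ quantities by indeterminates attached to vertex–value pairs. The count we want is then one coefficient of a polynomial, which we recover by interpolation from $(n+1)^{2r}$ integer evaluations.

It therefore suffices to compute a weighted count, with integer weights on vertex–value pairs, over any fixed class of proper assignments that includes all those with this profile.

**Cutting the range.** The profile specifies a ring $B_t$ that receives at most $n/r$ vertices. Let $C=\{\alpha:\rho(\alpha)<t\ell\}$. Cut the set $\{\alpha:\rho(\alpha)\ge(t+1)\ell\}$ at the pivot values into parts $O_0,\dots,O_r$. Then:

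- $|C|\le2r^2\ell$ and $|B_t|\le2r\ell$;
- values in two different sets among $C,O_0,\dots,O_r$ differ by at least $\ell$;
- an assignment with this profile puts at most $\lceil n/r\rceil$ vertices in each $O_i$.

We sum over the proper assignments that put at most $n/r$ vertices in $B_t$ and at most $\lceil n/r\rceil$ in each $O_i$.

Guess the set $S=c^{-1}(B_t)$ and a proper assignment of it. There are $2^{O(nb/r)}$ choices. Record the weight of the choice, and delete all conflicting values from the lists of $U=V\setminus S$.

For $X\subseteq U$, let $f_C(X)$ be the weighted number of proper assignments $X\to C$. Define $f_i(X)$ in the same way for $O_i$ when $|X|\le\lceil n/r\rceil$, and put $f_i(X)=0$ otherwise. Dynamic programming gives all nonzero $f_i(X)$ in time $2^{O(nb/r)}$.

**Combining the parts.** No constraint links two different parts. The remaining count is therefore the sum of $f_C(Y)\prod_if_i(X_i)$ over all partitions $U=Y\sqcup X_0\sqcup\dots\sqcup X_r$. Sets of total size $|U|$ partition $U$ exactly when they cover it. By inclusion–exclusion, the count is
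$$\sum_{W\subseteq U}(-1)^{|U\setminus W|}\,[z^{|U|}]\ \Big(\sum_{Y\subseteq W}f_C(Y)z^{|Y|}\Big)\prod_{i=0}^r\Big(\sum_{X\subseteq W}f_i(X)z^{|X|}\Big).$$

Each sum over $X$ has $2^{O(nb/r)}$ nonzero terms. For an integer $z$, the sum over $Y$ is a weighted count of the solutions of a binary constraint problem. Its domain is $C\cup\{\bot\}$, where $\bot$ means "not in $Y$" and is forced outside $W$. This domain has at most $2^b$ elements, so Corollary 6 applies. Using $n+1$ values of $z$ recovers the polynomial.

Since $b=O(\log\ell+\log\lambda)$ and $2^b\ge\lambda$, the total time is $2^{n+O(nb^5/\sqrt\lambda)}$. There are $2^{n+o(n)}$ calls to Corollary 6, so the total error probability is $2^{-\Omega(n)}$.

For the deterministic statement, take $r=\lfloor\lambda^{1/20}\rfloor$ and $b=\lceil\frac18\log\lambda\rceil$ instead. For fixed $\ell$ we still have $2r^2\ell+1\le2^b=k$. The exponent is $n+O(nb/r+nb/k+nk^3b^3/\sqrt\lambda)=n+o(n)$. ∎

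The proof used only that values at distance at least $\ell$ never conflict. It therefore applies to arbitrary binary constraints with that property.

## 5. Proof of Theorem 2

Once we know that $c(u)\le c(v)$, the constraint on $u,v$ is a linear inequality. We replace a dense system of these inequalities by a signed sum of forests. We then check the forests with a sum–product that has several scales, and compress it one scale at a time.

### 5.1 From inequalities to forests

**Lemma 7.** Let $(f_e)_{e\in A}$ be finitely many affine functions on a real affine space. Suppose that at every point, the functions vanishing there have linearly independent linear parts. Let $P=\{z: f_e(z)\ge0\text{ for all }e\}$. Let $\mathcal K$ be the family of sets $F\subseteq A$ whose functions all vanish at some common point of $P$. If no $f_e$ vanishes at $z$, then
$$[z\in P]=\sum_{F\in\mathcal K}(-1)^{|F|}\prod_{e\in F}[f_e(z)<0].$$

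*Proof.* Use induction on $|A|$. If $P$ is empty, both sides vanish. Otherwise independence gives a point where all $f_e>0$, and there both sides equal 1. Join this point to $z$ by a path that crosses the hyperplanes $H_e=\{f_e=0\}$ one at a time.

Suppose the path crosses $H_e$ at $z'$, from the positive side to the negative side. The left side changes by $-[z'\in P\cap H_e]$. The right side changes by the sum of the terms with $e\in F$. By induction, applied to the other functions restricted to $H_e$, this sum is also $-[z'\in P\cap H_e]$. A crossing in the other direction reverses both changes. ∎

Number the *arcs* $(u,v)\in V\times V$ from 1 to $n^2$. For the $i$-th arc put $\tilde w(u,v)=w(u,v)-2^{-i}$. Distinct sets of arcs then have distinct total $\tilde w$-weight. For $x,y\in\mathbb R^V$ define
$$f_{uv}(x,y)=y_v-x_u-\tilde w(u,v).$$

View arcs as edges between two copies of $V$. The arcs whose functions vanish at a given point form a forest, because the two alternating halves of a cycle would have equal weight. So Lemma 7 applies to every arc set $A\subseteq X\times X$. Write $\mathcal K(A)$ for the resulting family. Its members have fewer than $2|X|$ arcs. Evaluating at $(x,y)=(c,c)$ for an integer assignment $c$ gives
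$$\prod_{(u,v)\in A}[c(v)-c(u)\ge w(u,v)]=\sum_{F\in\mathcal K(A)}(-1)^{|F|}\prod_{(u,v)\in F}[c(v)-c(u)<w(u,v)].\tag{2}$$
Membership in $\mathcal K(A)$ can be tested by linear programming.

Call an arc set *tight* if it belongs to $\mathcal K(X\times Y)$ for some $X,Y\subseteq V$. Subsets of tight sets are tight.

**Lemma 8.** A tight set is determined by its in-degrees and out-degrees, and can be recovered from them in polynomial time.

*Proof.* Let the point $(x,y)$ witness $F\in\mathcal K(X\times Y)$. Any arc set $F'$ with the same degrees lies in $X\times Y$, so
$$\sum_{e\in F'}f_e(x,y)\ge0=\sum_{e\in F}f_e(x,y).$$
The terms in $x$ and $y$ are the same on both sides, so $\tilde w(F')\le\tilde w(F)$. Hence $F$ is the unique heaviest arc set with these degrees. A minimum-cost flow computation finds it. ∎

A vertex set of size $t$, or a tight set with $t$ arcs, can therefore be encoded in $O(1+t\log(9n/t))$ bits when $t$ is known. For every $2\le p\le n$, this is
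$$O(t\log p+n/p).\tag{3}$$

### 5.2 A sum–product with several scales

Fix an integer $m\ge2$ with $1/(m+1)<\varepsilon$. Constants may depend on $m$. Put
$$L=\log\ell,\qquad B=\lceil L^{1/(m+1)}\rceil,\qquad k_0=1,\qquad k_j=2^{B^j}\ \ (1\le j\le m),\qquad k=k_m.$$
We may assume that $L$ exceeds a large constant, since otherwise dynamic programming takes time $2^{O(n)}$. Then $k_1\ge L^3$. Also $k=n^{o(1)}$, because $L=O(\lambda)$.

Sort the vertices by key $(c(v),v)$, and cut the order into $k$ *leaves* of fixed, nearly equal sizes. Build a tree whose level $j$ has $k_j$ nodes, each covering $k/k_j$ consecutive leaves. A node $\alpha$ at level $j$ has a vertex set $X_\alpha$ of known size $O(n/k_j)$.

Guess the last key of every leaf, and call the values in these keys *boundaries*. An assignment of a leaf's vertex set is *admissible* if it is proper, respects the lists, has all its keys in that leaf's interval, and attains that leaf's last key.

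For an internal node $\alpha$, let $A_\alpha$ be the union of the sets $X_\beta\times X_\gamma$ over its children $\beta<\gamma$. We must count the partitions of $V$ into leaf sets, together with admissible assignments, such that $c(v)-c(u)\ge w(u,v)$ on every $A_\alpha$.

Apply (2) at every internal node. We now sum also over forests $F_\alpha\in\mathcal K(A_\alpha)$, with signs, and require every forest arc to be *violated*. The forests have $O(n)$ arcs in total.

**Short labels.** The *label* of $v$ is $c(v)$ if that value is within distance $\ell$ of a boundary, and $\bot$ otherwise. A label takes $O(L)$ bits. Every arc $(u,v)\in A_\alpha$ has a boundary in $[c(u),c(v)]$. So the arc is violated exactly when both labels are numbers and their difference is less than $w(u,v)$.

**Chunks.** For each internal node $\alpha$ and children $\beta<\gamma$, guess the size of the tight set $F_\alpha\cap(X_\beta\times X_\gamma)$. For each $\alpha$, these sizes must sum to less than $2|X_\alpha|$.

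List the arcs of this set lexicographically. For each $i\le m$ greater than the level of $\alpha$, cut the list into consecutive *$i$-chunks* of $(k/k_i)\lceil n/k\rceil$ arcs, the last possibly shorter. Chunks are tight, and the $(i+1)$-chunks refine the $i$-chunks. Altogether there are $O(k_i^2)$ $i$-chunks.

Introduce variables encoding each chunk and each non-root set $X_\alpha$. By (3) with $p=k_i^2$, the level-$i$ sets and the $i$-chunks take $O(nB^i)$ bits in total. Invalid codes always give value 0.

**Factors of level $j<m$.** There are two kinds.

- For each node $\alpha$ of level $j$, a factor reads $X_\alpha$, the children's sets, and the $(j+1)$-chunks of $F_\alpha$. It checks that the children's sets partition $X_\alpha$, and that the chunks are exactly those of some $F_\alpha\in\mathcal K(A_\alpha)$. If so, its value is $(-1)^{|F_\alpha|}$.
- For each $j$-chunk, a factor checks that its $(j+1)$-chunks are its consecutive parts.

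**Factors of level $m$.** A *client* is a leaf or an $m$-chunk. There are $O(k^2)$ clients. Each has a set $Y$ of $O(n/k)$ vertices, namely the leaf set or the endpoints of the chunk. These sets have total size $O(n)$.

Fix a partition of $V$ into $k$ blocks of size at most $2n/k$. For each client and block $W$, guess $|Y\cap W|$. Introduce a *message* that encodes a subset of $W$ of that size, with a label for each element.

Each client has a factor that reads its set or chunk and its messages, and checks that the messages name the sets $Y\cap W$. For a leaf, its value is the number of admissible assignments with the given labels. Dynamic programming finds this number in time $2^{O(n)}$. For a chunk, the value is 1 if the labels say that all its arcs are violated, and 0 otherwise.

It remains to make the labels consistent. Pack the messages of each block into batches that name at most $4n/k$ vertices, counted with multiplicity. Greedy packing gives $O(k)$ batches overall. Give each batch a variable holding a labelling of its whole block. A factor checks that this labelling agrees with the batch's messages, and equals the labelling of the block's next batch, if there is one.

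**Correctness and size.** The nonzero terms of this sum–product correspond bijectively to the contributing choices of leaf sets, forests and labels that fit the guesses. Each has the required weight. We guessed $O(k^3)$ polynomially bounded integers, so the answer is a sum of $2^{o(n)}$ such sum–products. Each has the following properties.

- Every variable is in at most two factors, and every factor can be evaluated in time $2^{O(n)}$.
- The factors of level $j$ have total size $O(nB^{j+1})$.
- For $j\ge1$, they have width $O(nL/k_j)$, which is at most $n/\sqrt{k_j}$.

The width bound, and the size bound at level $m$, follow from (3) with $p=k^4$, since only $O(k^3)$ objects are encoded.

### 5.3 Compressing the scales

For $j=m,m-1,\dots,2$ in turn, let $M_j\ge n$ bound the current size of level $j$. The recurrence below keeps $M_j=O(nL)$. Apply Lemma 4 to the factors of level $j$, declaring outer the variables that also occur at lower levels. Use
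$$d=M=M_j,\qquad r=k_{j-1},\qquad Q=\lfloor B/8\rfloor,\qquad\tau=L^{-3}.$$
The hypotheses hold because $r^{4Q}\le\sqrt{k_j}$. We obtain $2^{O(n)}$ terms. By linearity, the maps $\Lambda$ can be applied after summing against the lower levels.

Assign the new factors to level $j-1$. They have width $O(nL/k_{j-1})$ and can be evaluated in time $2^{O(n)}$. Every variable is still in at most two factors. There were $O(nB^j)$ outer variables, and $\delta=\Theta(\sqrt{(\log B)/B})$. Hence we can take
$$M_{j-1}=O\big(nB^j+M_j(\log B)^2/\sqrt B\big).$$

Starting from $M_m=O(nB^{m+1})$, we reach
$$M_1=O\big(nB^{(m+3)/2}(\log B)^{2m}\big)=O(nL^{1/2+\varepsilon}).$$
Level 0 has size $O(nB)$. There are $2^{O(n)}$ remaining sum–products, and we evaluate each by brute force. ∎

## 6. Proof of Theorem 3

The branching in Corollary 6 leaves a degree polynomial in the domain size. For bandwidth we need a much smaller degree, which the monotonicity of the constraints allows.

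**Lemma 9.** Let $\rho\ge0$ be an integer. Consider constraints $z(u)\le z(v)+\rho$, one for each arc $(u,v)$ of a digraph on $V$, with $z\in\{0,\dots,n\}^V$. In time $2^{O(n/\lambda)}$ we can list boxes $\prod_v[L_v,U_v]$ that cover all solutions. Each box comes with an arc set $A'$ of maximum degree at most $\lambda^6$, such that $U_u\le L_v+\rho$ for every arc $(u,v)\notin A'$.

*Proof.* Start with the full box and $A'=\emptyset$. A *token* is a triple $(u,v,\theta)$, where $(u,v)$ is an arc outside $A'$ and $\theta$ is an integer with $L_v+\rho<\theta\le U_u$. There are at most $n^3$ tokens, and no step will create any.

Let $\theta_u$ be the largest $\theta$ such that at least a quarter of the tokens leaving $u$ have value at least $\theta$. Let $\phi_v$ be the smallest $\theta$ such that at least a quarter of the tokens entering $v$ have value at most $\theta$.

Call an arc $(u,v)$ that carries tokens *good* if $\phi_v\le\theta_u$. A token on any other arc has $\theta>\theta_u$ or $\theta<\phi_v$. So good arcs carry at least half of all tokens.

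Repeat the following until no token remains. If some $u$ has at least $\lambda^3$ good outgoing arcs, branch into two cases.

1. If $z(u)<\theta_u$, set $U_u=\theta_u-1$. This destroys at least a quarter of the tokens leaving $u$.
2. If $z(u)\ge\theta_u$, set $L_v=\max(L_v,\theta_u-\rho)$ for every good arc $(u,v)$. This destroys at least a quarter of the tokens entering each of at least $\lambda^3$ vertices.

If there is no such $u$, move all good arcs to $A'$. This adds at most $n\lambda^3$ arcs and at least halves the number of tokens. Hence $|A'|=O(n\lambda^4)$ at the end.

Each of the $2n$ counts of entering or leaving tokens can lose a quarter only $O(\lambda)$ times. A path therefore has $O(n\lambda)$ branchings, of which $O(n/\lambda^2)$ are of the second kind. This gives $2^{O(n\log\lambda/\lambda^2)}$ leaves.

At each leaf, guess the values of the $O(n/\lambda^2)$ vertices that meet more than $\lambda^6$ arcs of $A'$. There are $2^{O(n/\lambda)}$ choices. Enforce those arcs by shrinking the intervals of their other endpoints, and remove them from $A'$. Discard empty boxes. ∎

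We now decide, for each $1\le\beta<n$, whether a graph $G$ has bandwidth at most $\beta$. Put $t=\lceil\lambda^{1/11}\rceil$.

### 6.1 The case $\beta\le n/\lambda^4$

Choose $O(\lambda^2)$ *walls*, each consisting of $\beta$ consecutive positions, so that the remaining *gaps* have length at most $n/\lambda^2$. Guess the vertex at every position within distance $\beta$ of a wall, including the wall itself. There are $2^{O(n/\lambda)}$ choices.

Delete the wall vertices. No edge can jump a wall, so each remaining component lies in one gap. If a component contains a guessed vertex, its gap is known. Any other component must be a component of $G$.

Guess the gaps of those with at least $t$ vertices, at a cost of $2^{O(n\log\lambda/t)}$. The smaller ones have $n^{o(1)}$ isomorphism types, so guess how many of each type go to each gap. The gaps can now be tested independently by brute force, in time $2^{O(n/\lambda)}$.

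### 6.2 The case $\beta>n/\lambda^4$

**Cells and slots.** Put $\rho=2^t$. The *cell* of a position $p\in\{0,\dots,n-1\}$ is $\lfloor p\rho/\beta\rfloor$. Its *slot* is its cell modulo $\rho$. Each slot has $O(\lambda^4)$ cells and $O(n/\rho)$ positions.

If the cells of two positions differ by less than $\rho$, the positions differ by less than $\beta$. If the cells differ by more than $\rho$, the positions differ by more than $\beta$.

Given a map $z$ from vertices to cells, call an edge $uv$ *critical* if $|z(u)-z(v)|=\rho$. A critical edge stays inside one slot. Call a slot *feasible* if its vertices can be placed bijectively on its positions, each in its own cell, so that its critical edges have length at most $\beta$.

A layout exists exactly when some $z$ has $|z(u)-z(v)|\le\rho$ on all edges and makes every slot feasible. Feasibility depends only on the isomorphism type of the slot's graph of critical edges, with vertices labelled by cells. It can be tested by brute force in time $2^{O(n\lambda/\rho)}$.

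Apply Lemma 9 to both orientations of all edges, and fix one box. Let $H$ consist of the edges with an orientation in $A'$. Call $v$ *anchored* if $z(v)\in\{L_v,U_v\}$. Within the box, edges outside $H$ automatically satisfy $|z(u)-z(v)|\le\rho$. Such an edge can be critical only if both its ends are anchored.

**Pieces.** Naming the slot of every vertex would take $nt$ bits. We will describe all the slots up to isomorphism with only $O(n\log\lambda)$ bits.

A *piece* is a nonempty vertex set together with an assignment of cells that lies in the box and within one slot. It is tagged as one of three kinds.

- A *free* piece has fewer than $t$ vertices, is connected by critical edges of $H$, and has no anchored vertex.
- An *anchored* piece has fewer than $t$ vertices, is connected by critical edges of $H$, and has an anchored vertex. Its *weight* is its number of vertices.
- A *long* piece is contained in a walk of at most $t$ vertices in $H$. Its weight is $t$.

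Since $H$ has degree at most $\lambda^6$, each vertex lies in $\lambda^{O(t)}$ pieces. There are at most $n\lambda^{O(j)}$ non-free pieces of weight $j$. For anchored pieces, this holds because an anchored vertex has only two possible cells, and its cell determines the slot. For long pieces, it holds because there are only $2^t$ slots.

A *certificate* is a partition of $V$ into pieces such that:

1. the resulting map $z$ has $|z(u)-z(v)|\le\rho$ on all edges;
2. no critical edge leaves a free piece;
3. the non-free pieces have total weight at most $3n$;
4. every slot is feasible.

A certificate yields a layout. Conversely, take a layout whose map $z$ lies in the box, and consider the components formed by the critical edges of $H$. A component with fewer than $t$ vertices is a free or anchored piece. No critical edge leaves a free one, because it has no anchored vertex.

For a component with $j\ge t$ vertices, cut a tour around a spanning tree into at most $3j/t$ walks of at most $t$ vertices. Assign each vertex to the first walk that visits it. This splits the component into long pieces of total weight at most $3j$. So a certificate exists, and it suffices to count certificates.

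**The sum–product.** Give each vertex a word naming its piece. Binary constraints enforce that these choices form a partition and satisfy conditions 1 and 2. They are needed only between vertices at distance at most $t$ in $H$. So the domain size and the degree are at most $k=2^b$, where $b=\Theta(t\log\lambda)$ and $k\ge\rho$.

Split $V$ into $O(\sqrt n)$ blocks of size $O(\sqrt n)$. Assign each piece to the block of its least vertex. For each block and slot, guess the number of chosen free pieces of each cell-labelled isomorphism type, and the number of chosen non-free pieces of each weight. These are $n^{1/2+o(1)}$ numbers. Discard guesses that violate condition 3, or that give a block or slot more pieces than it has vertices or positions.

For each block, slot and weight, introduce a *message* that encodes the set of chosen non-free pieces. Suppose $n_j$ pieces of weight $j$ are chosen, so that $\sum_jjn_j\le3n$. The messages have total length at most
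$$n^{1/2+o(1)}+\sum_{j\le t}\log\binom{n\lambda^{O(j)}}{n_j}=O(n\log\lambda).$$

Each block has a factor that checks its words against its messages and guesses. These factors have width $O(\sqrt n\,\lambda)$ and total size $O(nb)$.

Each slot has a factor that reads its $O(n\lambda/\rho)$ message bits and tests feasibility. It has enough information to do so. The messages identify the vertices in non-free pieces and their cells. By condition 2, the rest of the slot's critical graph is a disjoint union of free pieces of the guessed types.

The resulting sum–product counts the certificates that fit the guesses.

**Evaluation.** First apply Lemma 5 to the binary constraints and the block factors, with the messages as outer variables. Since $b^5=o(\sqrt\lambda)$, each resulting term has $O(n)$ inner variables.

Now include the slot factors and make the messages inner. We obtain sum–products of size at most $M=\Theta(n\log\lambda)$ and width $O(n\lambda/2^t)$, with each variable in at most two factors.

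Apply Lemma 4 with
$$d=M,\qquad r=\lceil\lambda\rceil,\qquad Q=\lfloor t/(8\log r)\rfloor,\qquad\tau=\lambda^{-3}.$$
Its hypotheses hold because $r^{4Q}\le2^{t/2}$. Here $\delta=\Theta(\log\lambda/\sqrt t)$, so each resulting term has $O(n(\log\lambda)^3/\sqrt t)$ variables. We evaluate it by brute force.

This step dominates all other costs, including those of Section 6.1. Since $\sqrt t\ge\lambda^{1/22}$, the total time is $2^{O(n/\lambda^{1/23})}$. Lemma 5 is used $2^{o(n)}$ times, so the error probability is $2^{-\Omega(n)}$. ∎
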